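# Confluence of geodesics and separating loops in planar maps of dimension larger than two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider local limits of random planar maps and ask what forces their geodesics to merge. We show that planarity and faster than quadratic growth are enough, whatever the law of the map. Any such limit has at most two Busemann functions, so that geodesics from a finite set to all distant vertices can be routed through two fixed vertices. Both the growth condition and the number two are optimal. The proof bounds the number of three-armed geodesic stars inside a loop by a constant times the square of its length. We apply the result to the graph distance on maps weighted by spanning trees or by a critical Fortuin–Kasteleyn model with $q<4$, including the Ising case $q=2$. We also show that these maps have no bi-infinite geodesic.

## 1. Introduction

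Confluence is among the clearest differences between a random surface and a smooth one. In the Euclidean plane, geodesics leaving a point in different directions never meet again. In the Brownian map, all geodesics leaving a typical point start out together [1]. Bouttier and Guitter [2] computed the laws of the common parts, and of the lengths of separating loops, for large quadrangulations. They suggested that confluence might be caused by baby universes, that is, regions attached to the rest of the surface by a short neck. They also asked what happens for maps coupled to critical matter, where their bijective methods give no access to distances.

Two kinds of results have been obtained since. In the uniform infinite quadrangulation [3] and triangulation [4], geodesics to infinity merge exactly and there is a single Busemann function. The proofs use decompositions specific to these models. In the continuum, confluence holds for the Liouville quantum gravity metrics [5], and a recent preprint [6] obtains these metrics as scaling limits of Fortuin–Kasteleyn (FK) maps. A scaling limit only shows that discrete geodesics come within a distance negligible at the macroscopic scale, and not that they meet. For tree-weighted maps, Busemann functions have been studied for a directed distance [7]. Bi-infinite geodesics have been ruled out for first-passage percolation on $\mathbb Z^2$ with independent nonatomic weights, under a moment condition [8]. We know of no exact confluence result for the graph distance on maps coupled to critical matter, nor of one that holds independently of the model.

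In this paper we prove such a result. Let $M_n$ be a random planar map with $n$ edges, rooted at a uniformly chosen oriented edge. We assume throughout that $M_n$ converges locally in law [9], possibly along a sequence of sizes, to a map $M$. We also assume that $M$ is almost surely a *map of the plane*: it is infinite and one-ended, and its vertices and faces have finite degrees. We write $d$ for the graph distance and $N_r$ for the least number of balls of radius $r$ needed to cover the vertices. Our only further hypothesis is

$$\liminf_{r\to\infty}\ r^2\,\nu(r)=0,\qquad\text{where}\quad \nu(r)=\limsup_{n\to\infty}\frac{\mathbb E\,N_r(M_n)}{n}. \tag{1.1}$$

It holds whenever $\nu(r)$ decays like $r^{-D}$ with a dimension $D>2$; see [10] for this notion of dimension.

A *ray* is a path $\gamma=(\gamma_k)_{k\ge0}$ with $d(\gamma_j,\gamma_k)=|j-k|$, and a *bigeodesic* is such a path indexed by $\mathbb Z$. The *Busemann function* of a ray is

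$$b_\gamma(v)=\lim_{k\to\infty}\big(d(v,\gamma_k)-k\big).$$

A *direction* is a Busemann function considered up to an additive constant.

**Theorem 1.** *Under (1.1), $M$ has almost surely at most two directions. Moreover, for every finite set $A$ of vertices and every $R$, there are vertices $g_1,g_2$ at distance at least $R$ from $A$ with the following property. For all but finitely many vertices $z$, each $a\in A$ is joined to $z$ by a geodesic passing through $g_1$ or $g_2$.*

This follows from a deterministic inequality. It concerns *$r$-forks*, which are faces from which three competing geodesics run to distance of order $r$. They are defined precisely in Section 2.

**Theorem 2.** *For every integer $r\ge1$, a finite planar map has at most $5000\,r^2N_r$ faces that are $r$-forks.*

Our application is to critical FK maps, in which a map is weighted by the partition function of the self-dual $q$-state Potts model. For $q=0$ the weight is the number of spanning trees.

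**Theorem 3.** *For $0\le q<4$, critical FK maps satisfy (1.1), so Theorem 1 applies to their local limit. This limit has almost surely no bigeodesic.*

Theorem 1 cannot be improved in this generality (Section 3.4). For FK maps we expect a single direction, but we do not exclude two.

The area computation in Section 2.1 is a discrete version of Ivanov's argument for minimal fillings of discs [11]; see also [12]. A closely related quadratic bound, on the number of patterns of distances to a face of a planar graph, was recently proved in [13]. Short separating loops were obtained from planarity in [14,15], and Section 2.2 is in the same spirit. Our contribution is to combine these ideas into Theorem 2 and to deduce confluence from it.

The plan is the following. Section 2 counts forks, first inside one loop and then in a whole map. Section 3 shows that three directions always produce a fork, proves Theorem 1, and gives a criterion excluding bigeodesics. Section 4 treats FK maps. Section 5 returns to baby universes and lists what remains open.

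## 2. Forks and separating loops

We use sources and delays, as in Miermont's bijection [16]. A face is an *$r$-fork* if it is incident to vertices $u_1,u_2,u_3$ at mutual distances at most $r$, and there are real delays $\tau_1,\tau_2,\tau_3$ and vertices $x_1,x_2,x_3$ with $d(u_i,x_i)>8r$, such that

$$d(x_i,u_i)+\tau_i<d(x_i,u_j)+\tau_j\qquad\text{for all } i\ne j. \tag{2.1}$$

In words, each of the three sources has a Voronoi cell reaching beyond distance $8r$.

By the triangle inequality, (2.1) remains true when $x_i$ is replaced by any vertex of a geodesic from $u_i$ to $x_i$. Replacing it by $u_i$ shows that the sources are distinct and that $|\tau_i-\tau_j|<r$. We may also take $d(u_i,x_i)=8r+1$, so being an $r$-fork is a local property.

### 2.1. Forks inside a loop

Let $D$ be a finite map drawn on a closed disc, whose boundary $\partial D$ is a simple cycle and whose inner faces have degree at most three. Give its edges positive integer lengths, and let $\ell$ be the length of $\partial D$. We view the edges as segments and write $d_D$ for the resulting distance between their points.

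An inner face is *split* if it has three distinct vertices $u_1,u_2,u_3$, and there are delays $\tau_i$ and boundary vertices $s_i$ such that

$$d_D(s_i,u_i)+\tau_i<d_D(s_i,u_j)+\tau_j\qquad\text{for all }i\neq j. \tag{2.2}$$

**Lemma 4.** *There are at most $2\ell^2$ split faces.*

*Proof.* For a vertex $u$, let $\varphi_u(s)=d_D(u,s)$ for $s\in\partial D$. This function is piecewise linear and 1-Lipschitz. Integrating counterclockwise, define

$$\omega(u,v)=\oint_{\partial D}\varphi_u\,d\varphi_v=-\omega(v,u).$$

Let $t$ be an inner face with three distinct vertices $u_1,u_2,u_3$ in counterclockwise order, and set

$$\mathcal A(t)=\omega(u_1,u_2)+\omega(u_2,u_3)+\omega(u_3,u_1)=\oint_{\partial D}(\varphi_{u_1}-\varphi_{u_3})\,d(\varphi_{u_2}-\varphi_{u_3}).$$

This is the signed area enclosed by the closed plane curve $\Phi=(\varphi_{u_1}-\varphi_{u_3},\varphi_{u_2}-\varphi_{u_3})$. It is therefore the integral, over $(\tau_1,\tau_2)\in\mathbb R^2$, of the winding number of $\Phi$ around the point $P=(-\tau_1,-\tau_2)$.

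*Computation of the winding number.* Set $\tau_3=0$. Let $C_i$ be the set of points $y$ of the edges of $D$ at which $d_D(y,u_i)+\tau_i$ is strictly smaller than the two other such quantities. The cells $C_i$ are disjoint, and $C_i$ contains every geodesic from $u_i$ to one of its points. A boundary point $s$ belongs to $C_1$, $C_2$ or $C_3$ according as $\Phi(s)-P$ lies in the sector

$$\{X<\min(0,Y)\},\qquad \{Y<\min(0,X)\},\qquad\text{or}\qquad\{X>0,\ Y>0\}.$$

These sectors are in counterclockwise order. For almost every $P$, the curve avoids $P$ and only finitely many boundary points lie in no cell.

If some cell misses $\partial D$, the curve avoids an open sector and the winding number is $0$.

Suppose that all three cells meet $\partial D$. Join a point inside $t$ to $u_1,u_2,u_3$ by three disjoint arcs within $t$. Any two cells, together with their two arcs, form a path-connected set disjoint from the third cell. By the Jordan curve theorem, two boundary points of one cell cannot separate, along $\partial D$, two boundary points of the union of the other two. Up to finitely many points, the cells therefore cut $\partial D$ into three arcs.

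Prolonging the three arcs within the cells gives three disjoint paths from the inside of $t$ to $\partial D$. Hence the boundary arcs appear counterclockwise in the order $1,2,3$, and the winding number is $1$.

Thus $\mathcal A(t)$ is the area of the set of delays for which all three cells reach $\partial D$. In particular $\mathcal A(t)\ge0$.

If $t$ is split, the inequalities (2.2) have a solution. They compare $\tau_1$, $\tau_2$ and $\tau_1-\tau_2$ strictly with integers. Their solution set therefore contains a whole open triangle of the arrangement of lines $\tau_1\in\mathbb Z$, $\tau_2\in\mathbb Z$, $\tau_1-\tau_2\in\mathbb Z$. So $\mathcal A(t)\ge 1/2$.

*Summation over the faces.* Add up $\omega$ along the counterclockwise contours of all inner faces. Faces with at most two distinct vertices contribute $0$, and inner edges cancel by antisymmetry. Only the boundary edges $(v,v')$ remain, and for these

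$$|\omega(v,v')|=\Big|\oint_{\partial D}(\varphi_v-\varphi_{v'})\,d\varphi_{v'}\Big|\le d_D(v,v')\,\ell .$$

Hence $\sum_t\mathcal A(t)\le\ell^2$, which proves the lemma. ∎

### 2.2. A network of short loops

Let $m$ be a finite planar map with at least one $r$-fork, and hence at least three vertices. Inside each $r$-fork $f$, draw three extra edges bounding a triangle $t_f$ whose vertices are the three sources. Add further extra edges until all faces have degree at most three, and call the resulting map $T$. Original edges have length $1$ and extra edges have length $9r$.

**Lemma 5.** *The map $T$ has a connected submap $H$ with at most $2N_r(m)$ faces, such that every face $F$ of $H$ satisfies:*

*(i) the contour of $F$ has length at most $33r$;*

*(ii) a geodesic of $m$ whose vertices all lie in the closure of $F$ has length at most $8r$.*

*Proof.* Choose $N=\max(N_r(m),3)$ vertices whose balls of radius $r$ cover $m$. A breadth-first search from these vertices gives a spanning forest of $m$ with $N$ trees, each of diameter at most $2r$. Contracting this forest in $T$ gives a map with $N$ vertices and faces of degree at most three.

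Since $N\ge3$, a face of degree one or two has an edge in common with a different face. Deleting this edge keeps the map connected and all face degrees at most three. We repeat until every face has degree exactly three. By Euler's formula there are then $2N-4\le 2N_r(m)$ faces.

Restore the forest. Together with the surviving edges it forms a spanning submap $H'$ of $T$. The contour of each face of $H'$ consists of three sides of surviving edges, alternating with three walks in trees of the forest. We obtain $H$ from $H'$ by repeatedly removing a vertex of degree one attached by a forest edge. This does not change the number of faces.

In $H$ the three walks no longer backtrack, so each is a simple path in a tree. The contour thus has length at most $3\cdot 9r+3\cdot2r$, which is (i).

As $H'$ is spanning, every vertex in the closure of $F$ belongs to one of the three trees. A geodesic visiting at most three trees has length at most $3\cdot2r+2\le8r$, which is (ii). ∎

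### 2.3. Counting all forks

Cut $T$ along $H$. Each face $F$ of $H$ becomes a disc $D$ as in Section 2.1, with $\ell\le33r$. We claim that every triangle $t_f$ is split in the disc that contains it.

Follow a geodesic of $m$ from $u_i$ to $x_i$. By (ii) it leaves the closure of $F$, so it has a first vertex $s_i$ on $H$, and $d(u_i,s_i)\le8r$. The portion up to $s_i$ lifts to a path in $D$ from the corner $u_i$ of $t_f$ to a boundary vertex, which we still call $s_i$. A path in $D$ either uses an extra edge or projects to a path in $m$. Therefore

$$d_D(s_i,u_i)\le d(s_i,u_i),\qquad d_D(s_i,u_j)\ge\min\big(d(s_i,u_j),\,9r\big).$$

Now (2.1) holds with $s_i$ in place of $x_i$, and $d(s_i,u_i)+\tau_i<9r+\tau_j$ because $|\tau_i-\tau_j|<r$. This gives (2.2).

To conclude, the number of $r$-forks is at most $2N_r(m)\cdot2(33r)^2\le5000\,r^2N_r(m)$. Theorem 2 is proved. ∎

## 3. Confluence

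Since $M$ is a limit of uniformly rooted maps, it satisfies the mass transport principle for oriented edges. In particular, a property that holds almost surely at the root edge holds almost surely at every edge [17].

Call a face an *infinite fork* if it is an $r$-fork for all large $r$. The event that the root face has degree at most $k$ and is an $r$-fork is local. By Theorem 2, its probability for $M$ is at most $2500\,k\,r^2\nu(r)$. Fatou's lemma and (1.1) then give:

$$\text{almost surely, } M \text{ has no infinite fork.} \tag{3.1}$$

### 3.1. Three directions produce a fork

In this subsection the map is an arbitrary map of the plane, and a Busemann function may include any real additive constant.

*Cells of Busemann functions.* Let $b$ be a Busemann function of a ray $\gamma$. It is 1-Lipschitz. A path is *$b$-descending* if $b$ decreases by one at each step. Such a path is a geodesic, and $g-b$ is nondecreasing along it for every 1-Lipschitz function $g$.

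The integers $d(v,\gamma_k)-k$ are nonincreasing in $k$ and bounded below. Hence, for each $v$ and all large $k$,

$$b(v)=d(v,\gamma_k)+b(\gamma_k), \tag{3.2}$$

and every geodesic from $v$ to $\gamma_k$ is $b$-descending.

Consider finitely many Busemann functions $b_i$, of rays $\gamma^i$. We always choose the constants so that the differences $b_i-b_j$ are non-integer. The *cells*

$$C_i=\{v:\ b_i(v)<b_j(v)\text{ for all }j\ne i\}$$

then partition the vertices. A $b_i$-descending path that starts in $C_i$ stays in $C_i$. By (3.2), a nonempty cell $C_i$ is connected and contains a tail of $\gamma^i$.

Suppose that a face has vertices $u_1,u_2,u_3$ in the three cells of $b_1,b_2,b_3$. Take $x_i=\gamma^i_k$ with $k$ large, and $\tau_i=-b_i(u_i)$. By (3.2),

$$d(x_i,u_j)+\tau_j=b_i(u_j)-b_j(u_j)-b_i(x_i).$$

For fixed $i$, this is strictly smallest at $j=i$. So *a face meeting three cells is an infinite fork.*

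Three cells need not meet at a face, since one of them may separate the other two. The next proof deals with this case.

**Proposition 6.** *A map of the plane with at least three directions has an infinite fork.*

*Proof.* Let $b_1,b_2,b_3$ represent distinct directions. Choose a finite set on which none of their differences is constant, and normalize them to have equal sums over this set. For each $i\neq j$ there is then a vertex where $b_i<b_j$. This remains true after a small change of constants making the differences non-integer. Following a descending path from that vertex shows that $b_i<b_j$ on a tail of $\gamma^i$. Thus $C_1,C_2,C_3$ are all nonempty. After relabeling, some edge $e_0$ joins $C_1$ to $C_2$.

*The interface.* The sets $U=\{b_1<b_2\}$ and $V=\{b_2<b_1\}$ are connected and infinite. The duals of the edges between $U$ and $V$ form a subgraph of the dual map in which all degrees are even. It therefore contains a simple cycle or a bi-infinite simple path $\Lambda$. The connected sets $U$ and $V$ lie on opposite sides of $\Lambda$. Hence $\Lambda$ crosses every edge between them, and it is not a cycle.

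Given a further Busemann function $g$, call a vertex *captured* if $g<\min(b_1,b_2)$ there. It suffices to find $g$ such that

$$e_0\text{ has no captured endpoint, and some edge crossed by }\Lambda\text{ has one.} \tag{3.3}$$

Indeed, two consecutive edges along $\Lambda$ then differ in this respect. Their common face meets the three cells of $b_1,b_2,g$.

If an edge crossed by $\Lambda$ has an endpoint in $C_3$, then $g=b_3$ satisfies (3.3). Assume from now on that this does not happen. The connected set $C_3$ then lies in $U$ or in $V$, say in $V$. So $U=C_1$ and $V=C_2\cup C_3$.

*A new ray.* Form a bi-infinite simple path $\Gamma$ from three pieces: an infinite path in $U$, the edge $e_0$, and an infinite path in $V$ that eventually follows $\gamma^3$. The set $\Gamma\cap C_2$ is finite.

The path $\Gamma$ divides the plane into two sides. Since $\Lambda$ crosses it exactly once, the two halves of $\Lambda$ lie on opposite sides. A tail of $\gamma^2$ lies strictly on one side. The half of $\Lambda$ on the other side provides infinitely many distinct vertices $p_j\in C_2$, strictly on that other side, each an endpoint of an edge crossed by $\Lambda$.

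Take a $b_2$-descending path from $p_j$ to the tail of $\gamma^2$. It stays in $C_2$ and must meet $\Gamma$. Along a subsequence, all these paths pass through the same vertex $z\in\Gamma\cap C_2$, and their reversed portions from $z$ to $p_j$ converge to a ray $\sigma$. We have $b_2(\sigma_k)=b_2(z)+k$.

For fixed $k$ and large $j$ in the subsequence, a $b_2$-descending path leads from $p_j$ to $\sigma_k$. Hence

$$(b_\sigma-b_2)(p_j)\le(b_\sigma-b_2)(\sigma_k)=-2k-b_2(z).$$

So $b_\sigma-b_2$ is unbounded below on the vertices $p_j$. Take $g=b_\sigma+c$, with $c$ so large that $e_0$ has no captured endpoint. Some $p_j$ is still captured, and (3.3) holds. ∎

### 3.2. Two gates

By (3.1) and Proposition 6, $M$ has almost surely at most two directions. Represent them by rays $\gamma^1,\gamma^2$, possibly equal, with Busemann functions $b_1,b_2$. Given $A$ and $R$, set $g_i=\gamma^i_k$. We take $k$ so large that $d(g_i,A)\ge R$ and, by (3.2),

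$$b_i(a)-b_i(g_i)=d(a,g_i)\qquad\text{for all }a\in A.$$

Suppose that for some $a\in A$ there are infinitely many $z$ such that no geodesic from $a$ to $z$ contains $g_1$ or $g_2$. Along a subsequence, geodesics from $a$ to $z$ converge to a ray $\sigma$, whose direction is that of some $b_i$. For large $j$, (3.2) gives

$$d(a,\sigma_j)-d(g_i,\sigma_j)=b_i(a)-b_i(g_i)=d(a,g_i).$$

Thus $g_i$ lies on a geodesic from $a$ to $\sigma_j$. Since $\sigma_j$ lies on a geodesic from $a$ to one of the vertices $z$, this is a contradiction. Theorem 1 is proved. ∎

The theorem translates back to finite maps by local convergence. Given $R$ and $\varepsilon>0$, there is $R'$ such that, for large $n$, the following holds with probability at least $1-\varepsilon$. Among any three vertices of $M_n$ at distance at least $R'$ from the root vertex, two are reached from it by geodesics sharing their first $R$ steps.

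### 3.3. Bi-infinite geodesics

Let $e$ be the root edge. If $e$ is not a loop and its endpoints have degree at least two, let $M/e$ be the map obtained by contracting it. We root $M/e$ at the oriented edge following $e$ around its origin. We say that $M$ *tolerates contraction* if, for every measurable set $\mathcal B$ of rooted maps,

$$\mathbb P(M\in\mathcal B)=0\quad\Longrightarrow\quad \mathbb P(M/e\text{ is defined and belongs to }\mathcal B)=0 .$$

**Proposition 7.** *If (1.1) holds and $M$ tolerates contraction, then $M$ has almost surely no bigeodesic.*

*Proof.* Let $\gamma$ be a bigeodesic, and let $b_+,b_-$ be the Busemann functions of its two halves. Then $b_\pm(\gamma_j)=\mp j$ for all $j\in\mathbb Z$, so the two directions are distinct. The triangle inequality gives $b_++b_-\ge0$ everywhere, with equality on $\gamma$.

Call a vertex a *pivot* if the map has a bigeodesic and every bigeodesic contains that vertex.

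*Almost surely $M$ has no pivot.* If it has one, there are exactly two directions. The function $\beta=b_+-b_-$ is then determined by the map, up to a sign and an additive constant. It is 2-Lipschitz, and it is monotone with steps of size $2$ along a bigeodesic.

For each vertex $v$, at most three pivots $o$ satisfy $|\beta(v)-\beta(o)|\le2$. Conversely, for a pivot $o$, the set $\{\beta\le\beta(o)\}$ and its complement are both infinite. As $M$ is one-ended, infinitely many edges join them. So infinitely many vertices $v$ satisfy $|\beta(v)-\beta(o)|\le2$.

For each such pair $(v,o)$, let each oriented edge leaving $v$ send mass $1/\deg(o)$ to each oriented edge leaving $o$. Every edge sends mass at most $3$, while an edge leaving a pivot receives infinite mass. The mass transport principle rules out pivots.

*Contraction creates a pivot.* Suppose that $e$ lies on a bigeodesic of $M$, and that $M/e$ has at most two directions. Contraction shortens any path by at most one. The image of the bigeodesic is thus a bigeodesic $\gamma$ of $M/e$, which we index so that $\gamma_0=o$ is the merged vertex. For $k\ge1$, a path from $\gamma_{-k}$ to $\gamma_k$ that avoids $o$ is a path of $M$, and so has length at least $2k+1$.

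Let $b_\pm$ be the Busemann functions of the halves of $\gamma$, and let $\eta$ be any bigeodesic of $M/e$. Its halves have the same two directions, so we may orient it to be $b_+$-descending. The sum $b_++b_-$ attains its minimum on $\eta$, as it does on $\gamma$, and hence vanishes on $\eta$.

Choose $j$ with $b_+(\eta_j)<0$ and $b_-(\eta_{-j})<0$. For large $k$, there is a $b_+$-descending path from $\eta_j$ to $\gamma_k$ and a $b_-$-descending path from $\eta_{-j}$ to $\gamma_{-k}$. Both avoid $o$, since $b_\pm(o)=0$. With the portion of $\eta$ between them, they form a path from $\gamma_{-k}$ to $\gamma_k$ of length

$$\big(b_-(\eta_{-j})+k\big)+2j+\big(b_+(\eta_j)+k\big)=2k .$$

This path must contain $o$. Hence $o\in\eta$, and $o$ is a pivot.

Almost surely $M$ has at most two directions and no pivot. By tolerance, the same is true of $M/e$ whenever it is defined. So the root edge almost surely lies on no bigeodesic, and then neither does any other edge. ∎

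### 3.4. Optimality

For square grids, $\nu(r)$ is of order $r^{-2}$. Their limit $\mathbb Z^2$ has infinitely many directions, since the horizontal ray at height $y_0$ has Busemann function $-x+|y-y_0|$. So (1.1) cannot be relaxed to $\nu(r)=O(r^{-2})$.

To see that two directions can occur, we use a variant of Laakso's graphs [18]. Let $G_0$ be an edge joining two poles. To obtain $G_{k+1}$ from $G_k$, replace each edge by a chain consisting of one edge, then eight parallel paths of length two, then one edge.

The map $G_k$ has $18^k$ edges, and each of them lies on a geodesic of length $4^k$ between the poles. It is a union of $18^{k-j}$ copies of $G_j$. Hence $\nu(4^j)\le18^{-j}$, and (1.1) holds.

The local limit is an increasing union of copies of the $G_j$, each placed uniformly and independently in the next. Infinitely often, the copy containing the root lies on one of the six inner parallel paths. It follows that the limit is a map of the plane and that both poles recede to infinity. The root therefore lies on a bigeodesic, and there are exactly two directions. This also shows that Proposition 7 needs a hypothesis beyond (1.1).

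## 4. Maps coupled to critical matter

For $q>0$, the critical FK map $M_n$ is a rooted map $m$ with $n$ edges, chosen with probability proportional to

$$Z(m)=\sum_{G\subset m}q^{\lambda(m,G)/2},\qquad \lambda(m,G)=e(G)+2c(G)-v(m).$$

Here $G$ runs over spanning subgraphs, and $e$, $c$, $v$ count edges, components and vertices. For $q=0$, $Z(m)$ is the number of spanning trees.

Chen [19, Theorem 1] proved that $M_n$ converges locally to a one-ended, locally finite map $M$ whose law is self-dual. In particular $M$ is a map of the plane. We fix $0\le q<4$.

### 4.1. Encoding by words

We recall the facts we need from Sheffield [20] and Chen [19]. Set $p=\sqrt q/(2+\sqrt q)<1/2$. Let $(X_t)_{t\in\mathbb Z}$ be independent letters $\mathsf h,\mathsf c,\mathsf H,\mathsf C,\mathsf F$, with respective probabilities

$$\tfrac14,\quad\tfrac14,\quad\tfrac{1-p}4,\quad\tfrac{1-p}4,\quad\tfrac p2 .$$

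Read the word from left to right. Each $\mathsf H$ is matched to the latest unmatched $\mathsf h$, each $\mathsf C$ to the latest unmatched $\mathsf c$, and each $\mathsf F$ to the latest unmatched lowercase letter. Whether $X_s$ and $X_t$ are matched depends only on $X_s,\dots,X_t$. Almost surely every letter is matched.

Set $L_0=0$. Let $L_t-L_{t-1}$ be $1$ if $X_t=\mathsf h$, $-1$ if $X_t$ is matched to an $\mathsf h$, and $0$ otherwise. Define $R$ in the same way using $\mathsf c$.

The walk $L$ is the contour function of a tree, with one edge for each $\mathsf h$. This tree has vertices $v_t$, and the tree distance between $v_s$ and $v_t$ is

$$L_s+L_t-2\min_{[s,t]}L .$$

For each $X_s=\mathsf c$ matched to $X_t$, we add an edge joining $v_s$ and $v_t$. We write $d$ for the distance in the resulting graph.

- **(a)** The same construction, applied to a word of length $2n$ conditioned to be entirely matched, gives the graph of $M_n$ [20].
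- **(b)** This conditioned word, seen from a uniform position, converges locally in law to $(X_t)_{t\in\mathbb Z}$ [19, Section 3].
- **(c)** The process $N^{-1/2}(L,R)_{\lfloor Nt\rfloor}$ converges in law, uniformly on compact intervals, to a planar Brownian motion. Its covariance is nondegenerate because $p<1/2$ [20, Theorem 2.5].

By (c), tree distances alone correspond to the borderline dimension two. We have to show that the other edges give a strict gain.

### 4.2. Shortcuts along a branch

For an integer $x\ge0$, let $\theta_x=\min\{j\ge0:L_{-j}=-x\}$ and $w_x=v_{-\theta_x}$. This is the ancestor of $v_0$ at tree distance $x$.

**Lemma 8.** *Almost surely, $d(w_0,w_x)/x\to0$.*

*Proof.* The $x$-th *block* consists of the letters $X_t$ with $-\theta_x<t\le-\theta_{x-1}$. Reading backwards from time $0$, the first block ends as soon as the word read contains an $\mathsf h$ that is unmatched within it. This is a stopping time.

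Every $\mathsf H$ or $\mathsf F$ in this block is matched inside it, because that $\mathsf h$ remains available. An earlier $\mathsf h$ is therefore unmatched at time $0$ if and only if it is unmatched at time $-\theta_1$. By induction, the blocks are independent and identically distributed.

For $x<y$, keep only the tree edges whose letter $\mathsf h$ lies in blocks $x+1,\dots,y$, and the other edges whose two letters both lie there. Let $D(x,y)\le y-x$ be the distance from $w_x$ to $w_y$ in this subgraph. It depends only on those blocks and is subadditive. By Kingman's theorem [21], $D(0,x)/x$ converges almost surely to a constant $\kappa$.

Fix $0<\varepsilon<1/4$. Consider the piecewise linear path that takes the values

$$(0,0),\quad(0,1),\quad(-1+2\varepsilon,1),\quad(-1+2\varepsilon,0)$$

at times $0,1,2,3$. By (c), the probability that both coordinates of $x^{-1}(L,R)_{-\lfloor x^2t\rfloor}$ stay within $\varepsilon$ of this path is bounded away from $0$ as $x\to\infty$.

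On this event $\theta_x>3x^2$. The maximal interval containing $[-2x^2,-x^2]$ on which $R>x/2$ is delimited by a matched pair, at times $s\in(-3x^2,-2x^2]$ and $t\in(-x^2,0]$. So $v_s$ and $v_t$ are adjacent.

The tree distance from $w_0$ to $v_t$ is at most $4\varepsilon x$. The tree distance from $v_s$ to $w_x$ is $L_s+x\le3\varepsilon x$. All the edges involved belong to the first $x$ blocks, so $D(0,x)\le7\varepsilon x+1$.

Since $\kappa$ is deterministic, $\kappa\le7\varepsilon$. Hence $\kappa=0$, and $d(w_0,w_x)\le D(0,x)$ gives the lemma. ∎

### 4.3. Covering by balls

Let $W_N=\{v_t:0\le t\le N\}$. We first show that its diameter for $d$ satisfies

$$N^{-1/2}\operatorname{diam}W_N\longrightarrow0\quad\text{in probability.} \tag{4.1}$$

Fix an integer $k$, and put $t_j=\lfloor jN/k\rfloor$ for $0\le j\le k$. The vertices $v_0$ and $v_{t_j}$ have a common ancestor within tree distance $2\max_{[0,N]}|L|$ of each. By (c), this is $O(\sqrt N)$ in probability. Lemma 8, applied by stationarity at times $0$ and $t_j$, gives $d(v_0,v_{t_j})=o(\sqrt N)$ in probability.

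For $t\in[t_j,t_{j+1}]$, the distance $d(v_t,v_{t_j})$ is at most twice the oscillation of $L$ on that interval. By (c), the largest of these oscillations is an arbitrarily small multiple of $\sqrt N$, with arbitrarily high probability, once $k$ is large. This proves (4.1).

*Expected number of balls.* Fix an integer $K$ and take $N=Kr^2$. Let $Y_r$ be the least number of balls of radius $r$ covering $W_N$. By (4.1), $\mathbb P(Y_r=1)\to1$ as $r\to\infty$. We next bound its second moment.

Let $\Delta(s,t)$ be the number of letters among $X_{s+1},\dots,X_t$ that are not matched within this range. It depends only on these letters, and

$$\Delta(s,t)=\big(L_s+L_t-2\min_{[s,t]}L\big)+\big(R_s+R_t-2\min_{[s,t]}R\big)\ \ge\ d(v_s,v_t).$$

Set $T_0=0$, and let $T_{i+1}$ be the first $t>T_i$ with $\Delta(T_i,t)=r$. The gaps $T_{i+1}-T_i$ are independent and identically distributed. By (c), there is $\alpha>0$ such that each gap exceeds $\alpha r^2$ with probability at least $1/2$, for all large $r$.

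The balls of radius $r$ around the vertices $v_{T_i}$ with $T_i\le N$ cover $W_N$. So $Y_r$ is at most the number of gaps needed to observe $\lfloor K/\alpha\rfloor+1$ gaps longer than $\alpha r^2$. Hence $\mathbb E\,Y_r^2$ is bounded as $r\to\infty$, and $\mathbb E\,Y_r\to1$.

*Return to finite maps.* Let $Y_{r,n}(t)\le N+1$ be the least number of balls of radius $r$ covering $\{v_t,\dots,v_{t+N}\}$ in $M_n$, with indices truncated at $2n$. Divide the word into intervals of length $N$ and average over the $N$ possible offsets. This gives

$$N_r(M_n)\le N+\frac1N\sum_{t=0}^{2n-1}Y_{r,n}(t).$$

In the infinite word, a covering of $W_N$ is witnessed by finitely many paths, and hence by finitely many letters. By (a) and (b), for a uniform position $t$ we thus have $\limsup_n\mathbb E\,Y_{r,n}(t)\le\mathbb E\,Y_r$. Therefore

$$r^2\nu(r)\le\frac{2\,\mathbb E\,Y_r}{K}.$$

Letting $r\to\infty$ and then $K\to\infty$ yields $r^2\nu(r)\to0$. This proves (1.1).

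### 4.4. Contraction

Let $e$ be an edge of a finite map $m$ that is not a loop, and let $u$ be its origin. There is a constant $C$, depending only on $q$, such that

$$Z(m)\le C\deg(u)\,Z(m/e). \tag{4.2}$$

For $q>0$, contracting an edge of $G$ leaves $\lambda$ unchanged, and adding $e$ to $G$ changes $\lambda$ by $\pm1$. This gives (4.2).

For $q=0$, the spanning trees containing $e$ correspond to those of $m/e$. In any other spanning tree, replace by $e$ the first edge of the tree path from $u$ to the other endpoint of $e$. Each tree containing $e$ arises in this way at most $\deg(u)-1$ times, which again gives (4.2).

Let $Z_n$ be the sum of $Z(m)$ over rooted maps with $n$ edges. Adding a pendant edge in the root corner is injective and does not decrease the weight, so $Z_{n-1}\le Z_n$. Moreover, a map rooted at $e$ is determined by the rooted map $m/e$ together with $\deg(u)$. With (4.2), this gives

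$$\mathbb P\big(M_n/e\text{ is defined and in }\mathcal B,\ \deg(u)\le k\big)\le Ck^2\,\mathbb P(M_{n-1}\in\mathcal B).$$

For sets $\mathcal B$ depending on a finite ball, this inequality passes to the local limit. It then extends to all measurable $\mathcal B$ by a monotone class argument.

To conclude, $M$ tolerates contraction. Proposition 7 completes the proof of Theorem 3. ∎

## 5. Conclusion and discussion

We have shown that confluence, up to an ambiguity between two directions, is a consequence of planarity and of a dimension larger than two. This gives a precise form to the baby universe picture proposed in [2]. By Lemma 4, a region bounded by a loop of length $\ell$ holds at most $2\ell^2$ split faces, whatever its area. What matters is therefore that the area be much larger than the square of the length of the neck. The neck need not be short compared with the radius of the region. No canonical decomposition into baby universes is needed either, since any network as in Lemma 5 will do.

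The proportion of forks allowed by Theorem 2 is of order $r^{2-D}$ when $\nu(r)$ is of order $r^{-D}$. For $D=4$, this is consistent with the fact that three-armed geodesic stars form a set of dimension two in the Brownian map [22].

Several questions remain. The first is whether FK maps have one direction or two. The example of Section 3.4 shows that excluding the second direction must use more than planarity and growth. The second is the case $q=4$, where the Brownian motion in (c) is degenerate and our proof of Lemma 8 does not apply. Finally, our method gives no exact laws for the lengths of the common parts. Finding the analogues of the distributions of [2] in the presence of critical matter remains open.

## References

[1] J.-F. Le Gall, *Geodesics in large planar maps and in the Brownian map*, Acta Math. **205** (2010), arXiv:0804.3012.

[2] J. Bouttier and E. Guitter, *Confluence of geodesic paths and separating loops in large planar quadrangulations*, J. Stat. Mech. (2009), arXiv:0811.0509.

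[3] N. Curien, L. Ménard and G. Miermont, *A view from infinity of the uniform infinite planar quadrangulation*, ALEA **10** (2013), arXiv:1201.1052.

[4] N. Curien and L. Ménard, *The skeleton of the UIPT, seen from infinity*, arXiv:1803.05249.

[5] E. Gwynne and J. Miller, *Confluence of geodesics in Liouville quantum gravity for $\gamma\in(0,2)$*, Ann. Probab. **48** (2020).

[6] OpenAI, *Metric-measure limits of subcritical FK and spanning-tree planar maps*, preprint (2026), github.com/openai/math.

[7] J. Borga, E. Gwynne and Y. Wang, *Directed distances in spanning-tree-decorated planar maps: exact exponent, scaling limit and universality*, arXiv:2609.22514.

[8] OpenAI, *No bigeodesics in planar first-passage percolation*, preprint (2026), github.com/openai/math.

[9] I. Benjamini and O. Schramm, *Recurrence of distributional limits of finite planar graphs*, Electron. J. Probab. **6** (2001).

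[10] F. Baccelli, M.-O. Haji-Mirsadeghi and A. Khezeli, *Unimodular Hausdorff and Minkowski dimensions*, Electron. J. Probab. **26** (2021).

[11] S. Ivanov, *Filling minimality of Finslerian 2-discs*, arXiv:0910.2257.

[12] M. Cossarini, *Discrete surfaces with length and area and minimal fillings of the circle*, PhD thesis, IMPA (2018).

[13] V. Fredslund-Hansen, S. Mozes and O. Weimann, *A tight bound for facial distance patterns in planar graphs*, arXiv:2608.07187.

[14] R. Lipton and R. Tarjan, *A separator theorem for planar graphs*, SIAM J. Appl. Math. **36** (1979).

[15] I. Benjamini and P. Papasoglu, *Growth and isoperimetric profile of planar graphs*, Proc. Amer. Math. Soc. **139** (2011).

[16] G. Miermont, *Tessellations of random maps of arbitrary genus*, Ann. Sci. Éc. Norm. Supér. **42** (2009), arXiv:0712.3688.

[17] D. Aldous and R. Lyons, *Processes on unimodular random networks*, Electron. J. Probab. **12** (2007).

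[18] T. Laakso, *Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\mathbb R^n$*, Bull. London Math. Soc. **34** (2002).

[19] L. Chen, *Basic properties of the infinite critical-FK random map*, Ann. Inst. Henri Poincaré D **4** (2017), arXiv:1502.01013.

[20] S. Sheffield, *Quantum gravity and inventory accumulation*, Ann. Probab. **44** (2016), arXiv:1108.2241.

[21] J. F. C. Kingman, *The ergodic theory of subadditive stochastic processes*, J. Roy. Statist. Soc. B **30** (1968).

[22] J.-F. Le Gall, *Geodesic stars in random geometry*, Ann. Probab. **50** (2022).
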